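\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\calclayout

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Gammahol}{\Gamma_{\mathrm{hol}}}
\newcommand{\Gammacon}{\Gamma_{\mathcal C^0}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Mhol}{M_{\mathrm{hol}}}
\newcommand{\Mtop}{M_{\mathrm{top}}}
\newcommand{\Ptop}{\bP_{\mathrm{top}}}
\newcommand{\odd}{\mathrm{odd}}
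\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\niv}{niv}
\DeclareMathOperator{\hniv}{niv_{Hdg}}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{Holomorphic maps detect the niveau filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to constant factors, how much of the rational cohomology of the space of continuous maps from a smooth projective variety $X$ to $\bP^m$ survives on the holomorphic maps of large degree $d$. The generator attached to an odd-dimensional homology class of $X$ has nilpotence order comparable to $d^p$, where $p$ is the least dimension of a subvariety carrying that class. The same holds for spaces of smooth hypersurfaces. As an application, we show that the generalised Hodge conjecture is equivalent to a statement about cup products in spaces of holomorphic maps.
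\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a connected smooth projective complex variety $X$ of dimension $n \geq 1$, a very ample line bundle $\cO(1)$ on it, and an integer $m \geq n$. We consider the inclusion
\begin{equation}\label{eq:inclusion}
    \Hol_d(X,\bP^m) = \Gammahol(\cO(d)^{m+1} - 0)/\bC^\times \ \subset\ \Gammacon(\cO(d)^{m+1} - 0)/\bC^\times = \Map_d(X,\bP^m)
\end{equation}
between spaces of nowhere vanishing sections modulo scalars. On the left are the holomorphic maps $X \to \bP^m$ which pull the hyperplane bundle back to $\cO(d)$. If $H^1(X;\bZ) = 0$, then \eqref{eq:inclusion} is up to homotopy the inclusion of all holomorphic maps of a given degree into the continuous ones. In general the right-hand side is equivalent to an $H^1(X;\bZ)$-cover of the continuous mapping space \cite[Proposition~2.6]{CS}.

The inclusion \eqref{eq:inclusion} is a homology isomorphism in a \emph{stable range} of degrees which grows linearly with $d$. This is due to Segal \cite{Segal} for curves, to Mostovoy \cite{Mostovoy} for projective spaces, and to Aumonier \cite{Aum24} in general. But the dimension of $\Hol_d(X,\bP^m)$ grows like $d^n$, so for $n \geq 2$ these theorems concern a vanishing fraction of the degrees. The classical computations beyond the stable range are for curves \cite{CCMM,KM}. For general $X$, Aumonier \cite{Aum25} organised the unstable homology into a Weiss tower with $O(d^n)$ layers, and identified a number of them linear in $d$. He remarked that what lies beyond appears to be very sensitive to the algebraic geometry of $X$.

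In this paper we follow the cohomology of the continuous mapping space through the whole unstable range, and we find that its fate is decided by the algebraic cycles on $X$. All coefficients are rational. The \emph{niveau} $\niv(\gamma)$ of a non-zero class $\gamma \in H_j(X)$ is the least dimension of a Zariski closed subset $Y \subset X$ such that $\gamma$ comes from $H_j(Y)$. The resulting filtration of $H_*(X)$ is Poincar\'e dual to the coniveau filtration. Choose a basis $\gamma_1,\dotsc,\gamma_a$ of $H_\odd(X)$ adapted to it, and put $p_i = \niv(\gamma_i)$. A standard computation, recalled in Proposition~\ref{prop:continuous}, gives
\begin{equation}\label{eq:stable-ring}
    H^*(\Map_d(X,\bP^m)) \cong F \otimes \bQ[y_1,\dotsc,y_a].
\end{equation}
Here $F$ is an explicit finite-dimensional algebra, and $y_i = y_{\gamma_i}$, where $y_\gamma$ is a class of degree $2m+1-j$ attached to $\gamma \in H_j(X)$. It measures linking with the sections which vanish somewhere on $\gamma$. Our main result is:

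\begin{maintheorem}\label{main:maps}
There are constants $c, C > 0$ such that, for all large $d$, the restriction
\[
    H^*(\Map_d(X,\bP^m)) \lra H^*(\Hol_d(X,\bP^m))
\]
\begin{enumerate}[label=(\roman*)]
    \item sends $y_i^k$ to zero whenever $k \geq Cd^{p_i}$, and
    \item is injective on the $F$-span of the monomials $y_1^{k_1} \cdots y_a^{k_a}$ with $k_i \leq cd^{p_i}$ for all $i$.
\end{enumerate}
\end{maintheorem}

Write $\height_d(\gamma)$ for the \emph{height} of $y_\gamma$ on $\Hol_d(X,\bP^m)$, that is, the largest $k$ such that $y_\gamma^k$ is non-zero there. Any non-zero class $\gamma$ of odd dimension belongs to an adapted basis, so the theorem gives
\begin{equation}\label{eq:height}
    \height_d(\gamma) \asymp d^{\,\niv(\gamma)}.
\end{equation}
The ring \eqref{eq:stable-ring} knows only the Betti numbers of $X$. The relations that it acquires on holomorphic maps know exactly which odd homology classes lie on subvarieties of each dimension.

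Part (i) is easy: a subvariety carrying $\gamma$ produces a relation. The substance is the converse, namely that an early relation produces a subvariety. This direction is effective, and a single relation for a single $d$ is enough, see Remark~\ref{rem:effective}.

The proof applies equally to the space $U_d \subset |\cO(d)|$ of smooth hypersurfaces in $X$. Taking first jets maps $U_d$ to $\Gammacon(J^1\cO(d) - 0)/\bC^\times$. This is again a homology isomorphism in a linear range \cite{Aum21}; see \cite{Tommasi} for the earlier computation of the stable cohomology when $X = \bP^n$. For large $d$ the cohomology of the target has the form \eqref{eq:stable-ring}, with $m$ replaced by $n$.

\begin{maintheorem}\label{main:hypersurfaces}
The conclusions of Theorem~\ref{main:maps} hold for the map
\[
    H^*\big(\Gammacon(J^1\cO(d) - 0)/\bC^\times\big) \lra H^*(U_d).
\]
\end{maintheorem}

Let us describe the difficulty. A monomial of length $k$ in the $y_i$ is governed by sections vanishing at $k$ points. Proofs of stability use that any $k$ points impose independent conditions, which holds only when $k = O(d)$. We need $k$ as large as a multiple of $d^n$. There the dependent configurations are complicated, and they have small codimension compared to $k$. We make no attempt to describe them. We show instead that a dependent configuration has many points on a subvariety moving in a comparatively small family. This forces suitable cohomology classes of $X^k$ to vanish on the whole dependent locus, and it is here that the niveau enters. A weight argument then reduces the existence of a relation of length $k$ to a question about $k+1$ points.

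The alternating cohomology of multiple point spaces which we use goes back to Vassiliev \cite{Vassiliev} and Goryunov--Mond \cite{GM}, and Tommasi \cite{Tommasi} combined such resolutions with mixed Hodge theory. Matroid partitions were applied to interpolation problems by Nagel and Trok \cite{NT}.

\subsection{Applications}
First, we obtain the true order of magnitude of the range in which \eqref{eq:inclusion} is surjective in homology. For simply connected $X$ it is at least quadratic in $d$, and it can be as large as $d^n$.

\begin{corollary}\label{cor:range}
Suppose that $H_\odd(X) \neq 0$. The first degree in which
\[
    H_*(\Hol_d(X,\bP^m)) \lra H_*(\Map_d(X,\bP^m))
\]
fails to be surjective is $\asymp d^{\,\min_i p_i}$. The total rank of this map is $\asymp d^{\,p_1 + \cdots + p_a}$.
\end{corollary}

Secondly, Hodge theory provides a lower bound $\hniv(\gamma)$ for the niveau. The generalised Hodge conjecture, in Grothendieck's form \cite{Grothendieck}, predicts that this bound is attained. It contains the usual Hodge conjecture.

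\begin{corollary}\label{cor:hodge}
The following are equivalent.
\begin{enumerate}[label=(\roman*)]
    \item The generalised Hodge conjecture holds for all smooth projective complex varieties.
    \item For every simply connected $X$ and every non-zero $\gamma \in H_j(X)$ with $j$ odd, the height of $y_\gamma$ in $H^*(\Hol_d(X,\bP^m))$ is $O(d^{\,\hniv(\gamma)})$ for one, equivalently any, choice of $\cO(1)$ and $m \geq \dim X$.
\end{enumerate}
\end{corollary}

The closest results that we know of express the usual Hodge conjecture through the local geometry of the discriminant in $|\cO(d)|$, by means of nodal hypersurfaces \cite{Thomas} or singularities of normal functions \cite{BFNP}. Friedlander and Mazur \cite{FM} compare the niveau filtration with one defined by homotopy groups of cycle spaces. By contrast, \eqref{eq:height} uses only a cohomology ring, and it detects every step of the filtration unconditionally. We do not prove any new case of the Hodge conjecture. Nor do we compute the unstable classes which do not come from continuous maps.

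\subsection*{Outline}
Section~\ref{sec:recollections} collects the Hodge theory that we need. In Section~\ref{sec:tautological} we construct the classes $y_\gamma$ and bound their heights from above. Section~\ref{sec:configurations} treats dependent configurations. Section~\ref{sec:relations} contains the weight argument and completes the proofs of Theorems~\ref{main:maps} and~\ref{main:hypersurfaces} and of Corollary~\ref{cor:range}. We deduce Corollary~\ref{cor:hodge} in Section~\ref{sec:hodge}, and work out examples in Section~\ref{sec:case-study}.

\subsection*{Conventions}
Subvarieties are closed and reduced, but may be reducible. We write $f \asymp g$ if $f/g$ stays between two positive constants for large $d$; these may depend on $X$, $\cO(1)$ and $m$. The slant product of a class $\theta \in H^*(S \times Y)$ with $\gamma \in H_*(Y)$ is written $\theta/\gamma \in H^*(S)$. The symmetric group $\Sigma_k$ permutes the factors of $X^k$, and $\Alt = \frac{1}{k!}\sum_\sigma \sgn(\sigma)\sigma^*$ is the projector onto the \emph{alternating} classes.

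\section{Recollections on Hodge theory}\label{sec:recollections}

\subsection{The niveau filtration}

Let $N_pH_j(X) \subset H_j(X)$ be the union of the images of $H_j(Y)$ over all subvarieties $Y \subset X$ of dimension at most $p$. It is a linear subspace.

\begin{definition}
A homogeneous basis of $H_\odd(X)$ is \emph{adapted} if every $N_pH_j(X)$ with $j$ odd is spanned by a subset of it.
\end{definition}

If $\gamma_1,\dotsc,\gamma_a$ is adapted, the element $\gamma_i^\vee \in H^\odd(X)$ of the dual basis annihilates $N_{p_i - 1}$. In other words,
\begin{equation}\label{eq:dual-basis}
    \gamma_i^\vee \text{ restricts to zero on every subvariety of dimension less than } p_i.
\end{equation}

\begin{definition}
The \emph{Hodge niveau} $\hniv(\gamma)$ of a non-zero class $\gamma \in H_j(X)$ is the least $p$ such that $\gamma$ lies in a rational Hodge substructure of $H_j(X)$ all of whose types $(-u,-v)$ satisfy $u,v \leq p$.
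\end{definition}

One always has $\hniv(\gamma) \leq \niv(\gamma)$, and the generalised Hodge conjecture asserts equality \cite{Grothendieck}. We will also use the following theorem of Deligne.

\begin{lemma}[{\cite[Proposition~8.2.7]{Deligne}}]\label{lem:deligne}
Let $g \colon W \to Y$ be a morphism of projective varieties, with $Y$ smooth and $W$ possibly reducible. If a class in $H^*(Y)$ pulls back to zero on $W$, then it restricts to zero on $g(W)$. Dually, $H_*(W)$ and $H_*(g(W))$ have the same image in $H_*(Y)$.
\end{lemma}

\subsection{Weights}\label{subsec:weights}

Let $Y$ be a connected smooth projective variety. For a constructible complex $\cF$ of sheaves of $\bQ$-vector spaces on $Y$, write
\[
    \Ext^i(\cF) = \Hom_{D(Y)}(\cF, \bQ_Y[i]).
\]
If $\cF$ underlies a complex of mixed Hodge modules, these groups carry mixed Hodge structures. We need three facts from Saito's theory \cite[Section~4]{Saito}.
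\begin{enumerate}[label=(W\arabic*)]
    \item\label{W1} Long exact sequences coming from triangles of mixed Hodge modules are sequences of mixed Hodge structures, hence strict for the weight filtration $W_\bullet$. The products $\Ext^i(\cF) \otimes \Ext^j(\cG) \to \Ext^{i+j}(\cF \otimes \cG)$ respect $W_\bullet$.
    \item\label{W2} If $\pi \colon Z \to Y$ is a morphism with $Z$ smooth and projective, then $\Ext^i(R\pi_*\bQ_Z)$ is pure of weight $i$.
    \item\label{W3} If all stalks $H^q(\cF_y)$ have weights $\leq q - w$, then $\Ext^i(\cF)$ has weights $\geq i + w$.
\end{enumerate}
For the last one, the hypothesis implies that $H^q(Y;\cF)$ has weights $\leq q-w$, and $\Ext^i(\cF)$ is dual to $H^{2\dim Y - i}(Y;\cF)(\dim Y)$.

\section{Tautological classes}\label{sec:tautological}

We treat the two main theorems together. From now on $\cE$ is a vector bundle of rank $r > n$ on $X$, and $V$ is a space of holomorphic sections generating it, chosen in one of two ways:
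\begin{itemize}
    \item for maps, $\cE = \cO(d)^{m+1}$ and $V = H^0(X,\cE)$;
    \item for hypersurfaces, $\cE = J^1\cO(d)$ and $V = H^0(X,\cO(d))$, embedded by taking jets.
\end{itemize}
We assume that $c_n(\cE) \neq 0$. This always holds in the first case. It holds for large $d$ in the second, where the degree of $c_n(\cE)$ is a polynomial in $d$ with leading term $(n+1)\deg(X)d^n$. We put
\[
    N = \dim V, \qquad \kappa = r - n \geq 1.
\]
Let $\bP \cong \bP^{N-1}$ be the space of lines in $V$, and let $\Ptop \simeq \bC\bP^\infty$ be the space of lines in the Banach space of continuous sections of $\cE$. The nowhere vanishing sections form open subsets
\[
    \Mhol \subset \bP, \qquad \Mtop \subset \Ptop,
\]
and we must study the restriction $H^*(\Mtop) \to H^*(\Mhol)$. On all these spaces $h$ denotes the hyperplane class.

\subsection{Continuous sections}

The tensor product of the hyperplane bundle with $\cE$ is a bundle on $\Ptop \times X$ with Euler class
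\[
    \chi = \sum_{i=0}^n h^{r-i} c_i(\cE).
\]
Its tautological section has no zero on $\Mtop \times X$, and so lifts $\chi$ to a relative class $\tau \in H^{2r}(\Ptop \times X, \Mtop \times X)$. We extend the slant product $\bQ[h]$-linearly. If $\xi \in \bQ[h] \otimes H_*(X)$ satisfies $\chi/\xi = 0$, the exact sequence of the pair provides a class
\[
    v \in H^*(\Mtop) \quad \text{with} \quad \partial v = \tau/\xi \in H^{*+1}(\Ptop,\Mtop).
\]
We say that $v$ has \emph{symbol} $\xi(v) = \xi$. We use this construction in two cases.
\begin{itemize}
    \item For $\gamma \in H_j(X)$ with $j$ odd we have $\chi/\gamma = 0$. We choose a class $y_\gamma$ of even degree $2r-1-j$ with symbol $\gamma$.
    \item Let $\delta_1,\dotsc,\delta_{a'},[X]$ be a homogeneous basis of the even homology of $X$. The class $\chi/[X]$ is a non-zero multiple of $h^\kappa$. So for $\delta_i \in H_{2j}(X)$ there is a unique $\lambda_i \in \bQ$ such that $\delta_i - \lambda_i h^{n-j}[X]$ is a symbol. We choose a class $z_i$ of odd degree $2r-1-2j$ with this symbol. Note that $n - j \geq 1$.
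\end{itemize}
We call the classes $y_i = y_{\gamma_i}$ and $z_i$ the \emph{generators}. The following is well known.

\begin{proposition}\label{prop:continuous}
We have $H^*(\Mtop) = F \otimes \bQ[y_1,\dotsc,y_a]$, where
\[
    F = \bQ[h]/(h^\kappa) \otimes \Lambda(z_1,\dotsc,z_{a'}).
\]
\end{proposition}
\begin{proof}
As $r > n$, there is a unique class $u \in H^{2r-1}(\cE - 0)$ whose coboundary is the Thom class. It defines a fibrewise rational equivalence $\cE - 0 \to X \times K(\bQ,2r-1)$, which induces a rational equivalence on section spaces \cite{Moller}. By Thom's computation \cite{Thom}, the cohomology of $\Gammacon(\cE - 0)$ is therefore the free graded commutative algebra on the classes
\[
    u_\gamma = \ev^*(u)/\gamma,
\]
where $\gamma$ runs through a basis of $H_*(X)$ and $\ev \colon \Gammacon(\cE-0) \times X \to \cE - 0$ is the evaluation.

Consider the Serre spectral sequence of $\Gammacon(\cE - 0) \to \Mtop \to \Ptop$. By construction $y_i$ and $z_i$ restrict to $\pm u_{\gamma_i}$ and $\pm u_{\delta_i}$, so these are permanent cycles. The remaining class $u_{[X]}$ transgresses to $\pm\chi/[X]$, a non-zero multiple of $h^\kappa$. The result follows.
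\end{proof}

Two choices of $y_\gamma$ differ by a multiple of a positive power of $h$. As $h^\kappa = 0$, their heights differ by less than $\kappa$. Our arguments apply to any choice.

\subsection{Relations from subvarieties}

\begin{proposition}\label{prop:upper}
Let $\gamma \in N_pH_j(X)$ with $j$ odd. There is a constant $C$, independent of $d$, such that $y_\gamma^k$ vanishes on $\Mhol$ for all $k \geq Cd^p$.
\end{proposition}
\begin{proof}
Let $Y \subset X$ be a subvariety of dimension at most $p$ carrying $\gamma$. The bundle $\cE$ is an extension of $d$th twists of fixed bundles, so $N_Y = \dim H^0(Y,\cE|_Y)$ is $O(d^p)$. Let $\Gamma \subset V$ and $\Gamma_Y \subset H^0(Y,\cE|_Y)$ be the open subsets of nowhere vanishing sections.

The pullback of $y_\gamma$ to $\Gamma$ is $\pm u_\gamma$. The formula defining $u_\gamma$ shows that it is pulled back along the restriction map $\Gamma \to \Gamma_Y$. Its degree is at least $2$, and $\Gamma_Y$ is a manifold of real dimension $2N_Y$, so $u_\gamma^{N_Y+1} = 0$ on $\Gamma$. By the Gysin sequence of the $\bC^\times$-bundle $\Gamma \to \Mhol$, the class $y_\gamma^{N_Y+1}$ is divisible by $h$ in $H^*(\Mhol)$. Hence $y_\gamma^{\kappa(N_Y+1)} = 0$ there.
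\end{proof}

\section{Dependent configurations}\label{sec:configurations}

We say that points $x_1,\dotsc,x_k \in X$ are \emph{independent in degree $e$} if for each $i$ there is a section of $\cO(e)$ which is non-zero at $x_i$ and vanishes at $x_j$ for all $j \neq i$. This section is devoted to the following statement.

\begin{proposition}\label{prop:configurations}
Let $e, b \geq 1$ be integers and put $t = 2n + b$. Let $\beta_1,\dotsc,\beta_k \in H^*(X)$ be homogeneous classes. Suppose that, for every $0 \leq q \leq n$, all but at most $b\binom{e+q}{q}$ of them restrict to zero on every subvariety of dimension at most $q$. Then there is a subvariety $B \subset X^k$ such that
\begin{enumerate}[label=(\roman*)]
    \item every tuple in $X^k - B$ is independent in degree $2te$, and
    \item $\Alt(\beta_1 \times \cdots \times \beta_k)$ restricts to zero on $B$.
\end{enumerate}
\end{proposition}

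\subsection{A criterion for independence}

We embed $X$ in the space of lines of $H^0(X,\cO(e))^\vee$. The \emph{rank} of a set of points of $X$ is the dimension of the span of the corresponding lines.

\begin{lemma}\label{lem:partition}
Let $x_1,\dotsc,x_k \in X$ be distinct points. If each subset of rank $\rho$ has at most $t\rho$ elements, then the points are independent in degree $2te$.
\end{lemma}
\begin{proof}
The Rado--Horn theorem \cite{Horn} states that a finite family of vectors can be partitioned into $t$ linearly independent subfamilies if and only if each subfamily of rank $\rho$ has at most $t\rho$ members. Choose such a partition of our points, and fix $i$.

Let $S$ be one of the parts. If $x_i$ is not in the span of $S - \{x_i\}$, some section of $\cO(e)$ vanishes on $S - \{x_i\}$ and not at $x_i$. Otherwise $x_i \notin S$, and $x_i$ has a unique expression in terms of $S$. Let $x \in S$ occur in it. Then $x_i$ lies neither in the span of $S - \{x\}$ nor in that of $x$. So a product of two sections of $\cO(e)$ vanishes on $S$ and not at $x_i$.

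The product of these sections over all parts has degree at most $2te$. Multiplying by a section which is non-zero at $x_i$, we can make its degree exactly $2te$.
\end{proof}

\subsection{Classes vanishing on fibres}

The next lemma is the usual Lusternik--Schnirelmann argument.

\begin{lemma}\label{lem:cup-length}
Let $f \colon W \to T$ be a morphism of projective varieties, and let $D \geq 2\dim_\bC T$. If $w_0,\dotsc,w_D \in H^*(W)$ restrict to zero on every fibre of $f$, then $w_0 \cdots w_D = 0$.
\end{lemma}
\begin{proof}
By proper base change, $T$ is covered by open sets on whose preimages all the $w_i$ vanish. Triangulate $T$ so finely that the star of each simplex lies in one of them. Let $O_i$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $i$-simplices. This union is disjoint, so $w_i$ vanishes on $f^{-1}(O_i)$ and lifts to $H^*(W,f^{-1}(O_i))$. As $O_0,\dotsc,O_D$ cover $T$, the product lifts to $H^*(W,W) = 0$.
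\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:configurations}]
For $\rho \geq 1$, consider the Grassmannian of $\rho$-dimensional subspaces of $H^0(X,\cO(e))^\vee$. Let $T_\rho$ be the Zariski closure of the set of subspaces spanned by $\rho$ points of $X$. It is projective of dimension at most $n\rho$. For $K \in T_\rho$ put $X_K = X \cap \bP(K)$. For each subset $I \subset \{1,\dotsc,k\}$ with $|I| > t\rho$, define the projective variety
\[
    W_{I,\rho} = \{ (x,K) \in X^k \times T_\rho \mid x_i \in X_K \text{ for all } i \in I \}.
\]
Let $B \subset X^k$ be the union of the diagonals $\{x_i = x_j\}$ and of the images of the finitely many $W_{I,\rho}$. A tuple outside $B$ satisfies the hypothesis of Lemma~\ref{lem:partition}, which proves (i).

By Lemma~\ref{lem:deligne}, it suffices for (ii) to show that our class vanishes on each diagonal and on each $W_{I,\rho}$. A diagonal is fixed pointwise by a transposition, so every alternating class vanishes on it. The hypothesis does not depend on the order of the $\beta_i$. It therefore only remains to show that $\beta_1 \times \cdots \times \beta_k$ vanishes on $W_{I,\rho}$.

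Let $q \leq n$ be the largest integer with $\binom{e+q}{q} \leq \rho$. A subvariety of $X$ of dimension $q'$ has rank at least $\binom{e+q'}{q'}$, because a general linear projection maps it onto $\bP^{q'}$. Hence $\dim X_K \leq q$ for \emph{every} $K \in T_\rho$. By hypothesis, all but at most $b\binom{e+q}{q} \leq b\rho$ of the $\beta_i$ vanish on every $X_K$. So there are at least
\[
    |I| - b\rho \geq 2n\rho + 1
\]
indices $i \in I$ for which $\beta_i$, pulled back along the $i$th coordinate, vanishes on every fibre of $W_{I,\rho} \to T_\rho$. The product of these classes is zero by Lemma~\ref{lem:cup-length}.
\end{proof}

\section{Relations between tautological classes}\label{sec:relations}

\subsection{The symbol of a relation}

Consider the multiple point spaces
\[
    Z_k = \{ ([s],x_1,\dotsc,x_k) \in \bP \times X^k \mid s(x_1) = 0, \dotsc, s(x_k) = 0 \}.
\]
The space $Z = Z_1$ is a projective bundle over $X$, and $Z_k$ is its $k$th fibre power over $\bP$. In general $Z_k$ is singular and has components of excess dimension. We write $\chi_i \in H^*(\bP \times X^k)$ for the pullback of $\chi$ along the $i$th coordinate.

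The \emph{length} of a monomial $h^j v_1 \cdots v_k$, where the $v_i$ are generators, is $k$. Let $P$ be a linear combination of monomials of length at most $k$, all of the same cohomological degree. Its \emph{symbol} $\xi(P) \in \bQ[h] \otimes H_*(X^k)$ is obtained by discarding the shorter monomials and replacing each $h^j v_1 \cdots v_k$ by
\[
    \pm h^j\, \xi(v_1) \times \cdots \times \xi(v_k).
\]
The sign is the Koszul sign arising in the proof below. It depends only on degrees and will play no role.

\begin{proposition}\label{prop:symbol}
Suppose that $P$ vanishes on $\Mhol$. Let $\theta \in H^*(\bP \times X^k)$ be an alternating class such that $\Alt(\theta \times 1) \in H^*(\bP \times X^{k+1})$ restricts to zero on $Z_{k+1}$. Then
\[
    (\theta \chi_1 \cdots \chi_k)/\xi(P) = 0 \quad \text{in } H^*(\bP).
\]
\end{proposition}
\begin{proof}
Let $\pi \colon Z \to \bP$ be the projection. Its image is $\Delta = \bP - \Mhol$. Choose a bounded complex of sheaves $\cA$ representing $R\pi_*\bQ_Z$, with a chain map $\eta \colon \bQ_\bP \to \cA$ representing the unit. The shifted mapping cone $\cK$ of $\eta$ sits in an exact sequence of complexes
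\[
    0 \lra \cA[-1] \lra \cK \overset{\epsilon}{\lra} \bQ_\bP \lra 0,
\]
which underlies a triangle of mixed Hodge modules. The map $\epsilon$ is a quasi-isomorphism over $\Mhol$. By the K\"unneth formula and proper base change, there is a $\Sigma_k$-equivariant isomorphism $H^*(\bP;\cA^{\otimes k}) \cong H^*(Z_k)$. We use the notation of Section~\ref{subsec:weights} with $Y = \bP$.

\smallskip
\noindent\emph{Step 1: lifting $P$.}
The tautological section on $\bP \times X$ vanishes exactly along $Z$. It thus lifts $\chi$ to a class with support in $Z$, that is, to a morphism $\bQ_Z \to \bQ_{\bP \times X}[2r]$. Pushing forward to $\bP$ and evaluating on $\xi \in \bQ[h] \otimes H_*(X)$, we obtain an element $\tau_\xi \in \Ext^*(\cA)$. By construction, its composite with the restriction map $\bQ_\bP \otimes H^*(X) \to \cA$ is given by
\begin{equation}\label{eq:ambient}
    H^*(X) \lra H^*(\bP), \qquad \beta \longmapsto (\beta\chi)/\xi.
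\end{equation}
The factorisation $\bQ_\bP \to \bQ_\Delta \to \cA$ of $\eta$ gives a map of exact sequences
\[
\begin{tikzcd}[column sep=small]
H^i(\bP) \arrow[r] \arrow[d, equal] & \Ext^i(\cK) \arrow[r] \arrow[d] & \Ext^{i+1}(\cA) \arrow[r] \arrow[d] & H^{i+1}(\bP) \arrow[d, equal] \\
H^i(\bP) \arrow[r] & H^i(\Mhol) \arrow[r, "\partial"] & H^{i+1}(\bP,\Mhol) \arrow[r] & H^{i+1}(\bP).
\end{tikzcd}
\]
The second vertical map is restriction to $\Mhol$, and the third sends $\tau_\xi$ to $\tau/\xi$. A diagram chase now shows that each generator $v$ of degree $i$, restricted to $\Mhol$, has a lift $\tilde v \in \Ext^i(\cK)$ which maps to $\tau_{\xi(v)}$. By \ref{W2} and the top row, $\tilde v$ lies in $W_{i+1}$.

We lift a monomial $h^j v_1 \cdots v_l$ with $l \leq k$ to $h^j\, \tilde v_1 \otimes \cdots \otimes \tilde v_l \otimes \epsilon^{\otimes (k-l)}$. If $P$ has degree $i$, this gives by \ref{W1} an element
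\[
    \widetilde P \in W_{i+k}\Ext^i(\cK^{\otimes k})
\]
which restricts to $P = 0$ on $\Mhol$. Let $R \in \Ext^{i+k}(\cA^{\otimes k})$ be the restriction of $\widetilde P$ to the subcomplex $\cA[-1]^{\otimes k}$. As $\epsilon$ vanishes on $\cA[-1]$, only the monomials of length $k$ contribute to $R$. By \eqref{eq:ambient}, the induced map $R \colon H^*(Z_k) \to H^*(\bP)$ satisfies
\begin{equation}\label{eq:residue}
    R(\theta|_{Z_k}) = (\theta\chi_1 \cdots \chi_k)/\xi(P).
\end{equation}

\smallskip
\noindent\emph{Step 2: weights.}
We claim that $\widetilde P \otimes \epsilon = 0$ in $\Ext^i(\cK^{\otimes (k+1)})$. Let $\iota \colon \Delta \to \bP$ be the inclusion, and consider the exact sequence
\[
    \Ext^i(\iota_*\iota^*\cK^{\otimes (k+1)}) \lra \Ext^i(\cK^{\otimes (k+1)}) \lra H^i(\Mhol).
\]
For $[s] \in \Delta$, the zero locus $\pi^{-1}[s]$ is a non-empty projective variety. Hence $H^q(\cK_{[s]})$ is its reduced cohomology in degree $q-1$, and has weights $\leq q-1$. The stalks of $\iota_*\iota^*\cK^{\otimes (k+1)}$ therefore have weights $\leq q - (k+1)$ in degree $q$. By \ref{W3}, the group on the left has weights $\geq i+k+1$. The element $\widetilde P \otimes \epsilon$ lies in $W_{i+k}$ and maps to zero on the right, so it vanishes by strictness.

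\smallskip
\noindent\emph{Step 3: symmetrising.}
Let $\cS^k \subset \cK^{\otimes k}$ be the subcomplex of symmetric tensors, and let $\Lambda^k \subset \cA^{\otimes k}$ be that of alternating tensors. Then $\Lambda^k[-k]$ is the complex of symmetric tensors in $\cA[-1]^{\otimes k}$. Ignoring differentials we have $\cK = \bQ_\bP \oplus \cA[-1]$, so there is an exact sequence of complexes
\[
    0 \lra \Lambda^{k+1}[-k-1] \lra \cS^{k+1} \xrightarrow{\ 1 \otimes \epsilon\ } \cS^k \lra 0.
\]
Let $\partial \colon \cS^k \to \Lambda^{k+1}[-k]$ be its connecting morphism. A local section $w$ of $\Lambda^k[-k] \subset \cS^k$ lifts to a fixed non-zero multiple of the symmetrisation of $w \otimes 1$, and the differential of $1 \in \cK$ is $\pm\eta(1)$. Hence on $\Lambda^k[-k]$ the morphism $\partial$ is a scalar multiple of $\Alt \circ (1 \otimes \eta)$.

By Step~2, the restriction of $\widetilde P$ to $\cS^k$ factors through $\partial$ in the derived category. So the restriction of $R$ to $\Lambda^k$ factors through $\Alt \circ (1 \otimes \eta)$. On cohomology, the latter map sends the alternating class $\theta|_{Z_k}$ to $\Alt(\theta \times 1)|_{Z_{k+1}} = 0$. We conclude by \eqref{eq:residue}.
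\end{proof}

\subsection{Independence of monomials}

We can now prove an explicit form of part (ii) of the main theorems.

\begin{theorem}\label{thm:lower}
Let $b = \dim H_*(X)$, let $t = 2n+b$, and let $e \geq 1$ be an integer with $d \geq (4n+2)te$. Then $H^*(\Mtop) \to H^*(\Mhol)$ is injective on the $F$-span of the monomials $y_1^{k_1} \cdots y_a^{k_a}$ such that $k_i \leq \binom{e+p_i}{p_i}$ for all $i$.
\end{theorem}
\begin{proof}
Suppose that a non-zero homogeneous element $P$ of this span vanishes on $\Mhol$. Expand $P$ in the monomial basis of Proposition~\ref{prop:continuous}, and let $k$ be the largest length which occurs. Recall that $h^\kappa = 0$. After multiplying $P$ by a power of $h$, we may assume that its part of length $k$ is a non-zero linear combination of monomials of the form $h^{\kappa-1}v_1 \cdots v_k$. We fix one which occurs. We will construct a class $\theta$ contradicting Proposition~\ref{prop:symbol}.

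\smallskip
\noindent\emph{Step 1: the dual class.}
Modulo $h$, the symbol of $v_i$ is a member $\alpha_i$ of our basis of $H_*(X)$. Let $\beta_i = \alpha_i^\vee \in H^*(X)$ be the corresponding member of the dual basis, and put
\[
    \beta = \Alt(\beta_1 \times \cdots \times \beta_k).
\]
This class pairs to zero with a product of basis elements, unless that product is a reordering of $\alpha_1 \times \cdots \times \alpha_k$. Its pairing with $\alpha_1 \times \cdots \times \alpha_k$ is non-zero. Indeed, only classes of odd dimension are repeated, so for a permutation fixing the sequence $(\alpha_i)$ the Koszul sign cancels the sign of the permutation. Consequently
\begin{equation}\label{equation:pairing}
    \beta/\xi(P) \equiv \lambda h^{\kappa-1} \pmod{h^\kappa} \quad \text{for some } \lambda \in \bQ^\times.
\end{equation}

\smallskip
\noindent\emph{Step 2: the test class.}
Since $b = a + a' + 1$, we have $k + 1 \leq b\binom{e+n}{n}$. Moreover
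\[
    \dim H^0(X,\cO(d)) \geq \binom{d+n}{n} \geq \frac{d+1}{e+1}\binom{e+n}{n} \geq (2n+1)\,b\binom{e+n}{n}.
\]
Both for maps and for hypersurfaces, it follows that
\begin{equation}\label{eq:enough-sections}
    N \geq (k+1)(r+n).
\end{equation}
The class $\chi$ is invertible in $H^*(X)[h^{\pm 1}]$, and its inverse involves only the powers of $h$ from $h^{-r-n}$ to $h^{-r}$. Put
\[
    G_l = h^N(\chi_1 \cdots \chi_l)^{-1} \in H^*(X^l)[h^{\pm 1}].
\]
This class is $\Sigma_l$-invariant. By \eqref{eq:enough-sections}, both $G_{k+1}$ and $h^{-\kappa}G_k$ are polynomials in $h$. We may therefore define an alternating class on $\bP \times X^k$ by
\[
    \theta = h^{-\kappa}G_k \cdot \beta.
\]
We have $\theta\chi_1 \cdots \chi_k = h^{N-\kappa}\beta$. As $h^N = 0$ on $\bP$, equation \eqref{equation:pairing} gives
\begin{equation}\label{eq:non-zero}
    (\theta\chi_1 \cdots \chi_k)/\xi(P) = \lambda h^{N-1} \neq 0.
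\end{equation}

\smallskip
\noindent\emph{Step 3: vanishing on $Z_{k+1}$.}
Using $G_k = G_{k+1}\chi_{k+1}$ and $h^{-\kappa}\chi = \sum_j h^{n-j}c_j(\cE)$, we find
\begin{equation}\label{eq:coboundary}
    \Alt(\theta \times 1) = \sum_{j=0}^n h^{n-j}\, G_{k+1} \cdot \omega_j, \qquad \omega_j = \Alt\big(\beta_1 \times \cdots \times \beta_k \times c_j(\cE)\big).
\end{equation}
Fix $j$. We check that $\beta_1,\dotsc,\beta_k,c_j(\cE)$ satisfy the hypothesis of Proposition~\ref{prop:configurations}. By \eqref{eq:dual-basis}, the only ones that can be non-zero on a subvariety of dimension at most $q$ are $c_j(\cE)$, the $\delta_i^\vee$, and the $\gamma_i^\vee$ with $p_i \leq q$. Counted with repetitions, their number is at most
\[
    1 + a' + \sum_{i \,:\, p_i \leq q}\binom{e+p_i}{p_i} \leq b\binom{e+q}{q}.
\]
Let $B \subset X^{k+1}$ be the subvariety provided by that proposition, and let $U$ be its complement. Write $Z_B$ and $Z_U$ for their preimages in $Z_{k+1}$.

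For $(x_1,\dotsc,x_{k+1}) \in U$, the evaluation $V \to \bigoplus_i \cE_{x_i}$ is surjective. To see this, let $f_i$ be a section of $\cO(2te)$ vanishing at all the points except $x_i$. The sections in $f_i^2 \cdot H^0(X,\cO(d-4te))$ have zero first jet at the other points. They have arbitrary first jet at $x_i$, because $d - 4te \geq 1$.

Thus $Z_U \to U$ is the bundle of lines in the kernel of the evaluation. That kernel has rank $N - (k+1)r$ and total Chern class $(c(\cE) \times \cdots \times c(\cE))^{-1}$. The relation in the projective bundle formula is therefore exactly
\[
    G_{k+1} = 0 \quad \text{in } H^*(Z_U).
\]
On the other hand $\omega_j$ vanishes on $B$, so its pullback to $Z_{k+1}$ lifts to $H^*(Z_{k+1},Z_B) = H^*_c(Z_U)$. The action of $H^*(Z_{k+1})$ on this group factors through $H^*(Z_U)$. Hence $G_{k+1}\omega_j$ vanishes on $Z_{k+1}$.

This holds for every $j$, so $\Alt(\theta \times 1)$ vanishes on $Z_{k+1}$ by \eqref{eq:coboundary}. Proposition~\ref{prop:symbol} now contradicts \eqref{eq:non-zero}.
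\end{proof}

\begin{remark}\label{rem:effective}
With $d$ and $e$ as in the theorem, suppose that $y_\gamma^k$ vanishes on $\Mhol$ for some $k \leq \binom{e+p+1}{p+1}$. Then $\gamma$ is carried by a subvariety of dimension at most $p$.
\end{remark}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems~\ref{main:maps} and~\ref{main:hypersurfaces}]
Part (i) is Proposition~\ref{prop:upper}. For part (ii), apply Theorem~\ref{thm:lower} with $e = \lfloor d/((4n+2)t) \rfloor$, and use $\binom{e+p}{p} \geq e^p/p!$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
Surjectivity in homology is dual to injectivity in cohomology. Let $p = \min_i p_i$. In a monomial of degree at most $cd^p$, each $y_i$ has exponent at most $cd^{p_i}$. So the restriction is injective in these degrees. If $p_i = p$, then $y_i^{\lceil Cd^p \rceil}$ is a non-zero element of the kernel, of degree $O(d^p)$. Finally, the total rank lies between $\dim F \cdot \prod_i cd^{p_i}$ and $\dim F \cdot \prod_i \lceil Cd^{p_i} \rceil$.
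\end{proof}

\section{Application: the Hodge conjecture}\label{sec:hodge}

Formula \eqref{eq:height} concerns classes of odd dimension, whereas algebraic cycles have even dimension. We pass from one to the other by taking products with elliptic curves.

\begin{lemma}\label{lem:elliptic}
A class $\gamma \in H_j(X)$ lies in $N_pH_j(X)$ if and only if
\[
    \gamma \times H_1(E) \subset N_{p+1}H_{j+1}(X \times E)
\]
for every elliptic curve $E$.
\end{lemma}
\begin{proof}
If $Y$ carries $\gamma$, then $Y \times E$ carries $\gamma \times H_1(E)$. For the converse, let $(E_s)$ be the Legendre family over $S = \bP^1 - \{0,1,\infty\}$. For each $s$, some subvariety of $X \times E_s$ of dimension at most $p+1$ carries $\gamma \times H_1(E_s)$.

We first put these subvarieties in a family. The relative Hilbert scheme is a countable union of connected locally closed strata, over each of which the homology groups of the universal subscheme form a local system. The spaces $\gamma \times H_1(E_s)$ form a local subsystem of $H_*(X \times E_s)$, so the property of carrying them is constant on each stratum. As $S$ is uncountable, some stratum with this property, and with fibres of dimension at most $p+1$, dominates $S$. Take a curve in it which dominates $S$, resolve the total space of the family over that curve, and shrink the curve. We obtain a smooth projective family $\cY \to T$ with fibres of dimension at most $p+1$, a non-constant map $s \colon T \to S$, and a family of maps
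\[
    (f,g) \colon \cY_t \lra X \times E_{s(t)}.
\]
By Lemma~\ref{lem:deligne}, their images in homology contain $\gamma \times H_1(E_{s(t)})$.

Now let $0$ be a point of the completion of $T$ which lies over a puncture of $S$. By semistable reduction \cite{KKMS}, after a finite base change we may assume the following: the family extends over $0$ with smooth total space, the fibre $\cY_0$ is reduced with normal crossings, and $f$ extends to a morphism to $X$. Let $Y \subset X$ be the image of the singular locus of $\cY_0$. It has dimension at most $p$. Let $O \subset X$ be an open neighbourhood which deformation retracts onto $Y$.

The family is a submersion along the smooth locus of $\cY_0$. For $t$ near $0$, the monodromy $\mu$ around $0$ is therefore represented by a diffeomorphism of $\cY_t$ supported in $f^{-1}(O)$. In particular every class in the image of $\mu - 1$ is carried by $\cY_t \cap f^{-1}(O)$. The local monodromy on $H_1(E_{s(t)})$ has infinite order, so we can choose $\alpha \in H_1(E_{s(t)})$ with $(\mu - 1)\alpha \neq 0$. Choose $\zeta \in H_*(\cY_t)$ mapping to $\gamma \times \alpha$. Then
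\[
    \gamma \times (\mu - 1)\alpha = (f,g)_*(\mu - 1)\zeta
\]
is carried by $O \times E_{s(t)}$. By the K\"unneth formula $\gamma$ is carried by $O$, hence by $Y$.
\end{proof}

Together with \eqref{eq:height}, this shows that heights also determine the niveau filtration in even dimensions. The subspace $N_pH_{2p}(X)$ is spanned by the classes of algebraic cycles, so we obtain in particular:

\begin{corollary}
A non-zero class $\gamma \in H_{2p}(X)$ is algebraic if and only if, for every elliptic curve $E$ and every non-zero $\alpha \in H_1(E)$, the height of $y_{\gamma \times \alpha}$ in $H^*(\Hol_d(X \times E,\bP^{n+1}))$ is $o(d^{p+2})$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:hodge}]
By \eqref{eq:height}, statement (ii) says that $\niv = \hniv$ for classes of odd dimension on simply connected varieties. So (i) implies (ii).

Assume (ii), and let $X$ be arbitrary. Embed $X$ in a projective space with codimension $l + 1 \geq 2$. The blow-up $X'$ along $X$ is simply connected. The blow-up formula provides maps
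\[
    H_j(X) \lra H_{j+2l}(X') \lra H_j(X)
\]
induced by algebraic correspondences, whose composite is the identity. The first raises the Hodge niveau by at most $l$. The second sends $N_{p+l}$ into $N_p$, by the functoriality of the coniveau filtration \cite{AK}. Hence $\niv = \hniv$ in odd dimensions on every smooth projective variety.

Finally, let $\gamma$ have even dimension and Hodge niveau $p$. For any elliptic curve $E$, the non-zero classes in $\gamma \times H_1(E)$ have odd dimension and Hodge niveau at most $p+1$. They thus have niveau at most $p+1$, and Lemma~\ref{lem:elliptic} gives $\niv(\gamma) \leq p$.
\end{proof}

\section{Case study}\label{sec:case-study}

We end by evaluating the exponent $\sigma(X) = p_1 + \cdots + p_a$ of Corollary~\ref{cor:range} in some examples. The ring \eqref{eq:stable-ring} is generated in degrees at most $2m+1$, and these lie in the stable range of \cite{Aum24} when $d$ is large. Its image is then the subring of $H^*(\Hol_d(X,\bP^m))$ generated in those degrees. So $\sigma(X)$ depends only on the sequence of homotopy types of the spaces $\Hol_d(X,\bP^m)$.

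\subsection{Curves and surfaces}
By the Lefschetz hyperplane theorem, every non-zero class in $H_1(X)$ has niveau $1$. On a surface, every non-zero class in $H_3(X)$ has niveau $2$. Hence $\sigma(X) = b_1(X)$ for a curve and $\sigma(X) = 3b_1(X)$ for a surface. In these dimensions the exponent is a topological invariant.

\subsection{Threefolds}
Let $X$ be a simply connected threefold. Its odd homology is $H_3(X)$, in which non-zero classes have niveau $2$ or $3$. The subspace $N_2H_3(X)$ is the first rational homology of the algebraic part $J_{\mathrm{alg}}(X)$ of the intermediate Jacobian. Therefore
\[
    \sigma(X) = 3b_3(X) - 2\dim J_{\mathrm{alg}}(X).
\]
For a cubic threefold the whole intermediate Jacobian is algebraic. So $\sigma(X) = 20$, and \eqref{eq:inclusion} is surjective in homology up to a degree of order $d^2$. For a very general quintic the algebraic part is zero. So $\sigma(X) = 612$, and surjectivity persists up to a degree of order $d^3$, a fixed proportion of the dimension of $\Hol_d(X,\bP^m)$.

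\subsection{Products of three elliptic curves}
Let $X = E_1 \times E_2 \times E_3$, with a product polarisation and with symplectic bases $\alpha_i,\alpha_i'$ of the groups $H_1(E_i;\bZ)$. Consider the class
\[
    \gamma = (\alpha_1 \times \alpha_2' - \alpha_1' \times \alpha_2) \times \alpha_3 \in H_3(X).
\]
For very general curves, the Hodge structure $H_1(E_1) \otimes H_1(E_2) \otimes H_1(E_3)$ is simple and has a component of type $(-3,0)$. Hence $\height_d(\gamma) \asymp d^3$.

Suppose instead that $E_1 = E_2$ as marked curves. The first factor of $\gamma$ is then a combination of the diagonal and the two axes of $E_1 \times E_2$, so $\height_d(\gamma) \asymp d^2$. The two varieties lie in the same connected polarised family, and their spaces of continuous maps are homeomorphic. Their spaces of holomorphic maps are told apart by the order of growth of a single height.

\end{document}
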